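\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\La}{\mathcal{L}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Cyclicity of the peripheral spectrum using positive kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the peripheral spectrum of every positive operator on a complex Banach lattice is cyclic, and we obtain the corresponding statement for generators of positive semigroups. No growth assumption is made. More precisely, the algebraic multiplicity of a peripheral spectral value $\lambda$ is at most that of $\lambda^{k}$, so that the essential part of the peripheral spectrum is cyclic as well. Both results follow from a theorem on Fourier transforms of positive operator-valued kernels. For operators and semigroups of polynomial growth we then turn the argument into a resolvent estimate.
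\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a positive operator with spectral radius $1$ on a complex Banach lattice $X$. The long-time behavior of the powers of $T$ depends on the \emph{peripheral spectrum} $\sigma(T)\cap\T$, and one would like to know what positivity implies about this set. For matrices, Perron--Frobenius theory shows that it is \emph{cyclic}:
\begin{equation}\label{eq:cyclic}
\lambda\in\sigma(T)\cap\T\quad\Longrightarrow\quad\lambda^{k}\in\sigma(T)\qquad(k\in\Z).
\end{equation}
Lotz \cite{Lotz} and Krieger \cite{Krieger} proved \eqref{eq:cyclic} on arbitrary Banach lattices under the Abel condition
\begin{equation}\label{eq:Abel}
\sup_{a>0}\,a\|R(1+a,T)\|<\infty .
\end{equation}
It is enough to assume \eqref{eq:Abel} on the quotients of a finite chain of invariant closed ideals, which covers the case where $1$ is a pole of the resolvent (see \cite[Section V.4]{Schaefer}). Whether \eqref{eq:cyclic} holds for \emph{every} positive operator is a question that dates from this period. It is stated as an open problem by Gl\"uck in \cite{Gluck16,Gluck18}, and these articles contain the most general sufficient conditions known to us. For generators of positive semigroups, Derndinger \cite{Derndinger} and Greiner \cite{Greiner} obtained the additive analogue of \eqref{eq:cyclic}, again under additional assumptions such as the analogue of \eqref{eq:Abel} (see \cite[Chapter C-III]{Nagel}).

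Condition \eqref{eq:Abel} is restrictive. On $L^{p}$, $1<p<\infty$, it forces $\|T^{n}\|=O(n^{1-\varepsilon})$ for some $\varepsilon>0$, as was recently shown by Arnold \cite{Arnold}. On the other hand, faster polynomial growth occurs naturally, for instance for Schr\"odinger semigroups and operator matrices (see \cite{RV} and the references there).

Our main theorem answers the question affirmatively, and it also takes multiplicities into account. We write $\nu(\lambda,T)\in\{0,1,2,\ldots,\infty\}$ for the algebraic multiplicity of $\lambda$. It is $0$ if $\lambda\in\rho(T)$, the rank of the spectral projection if $\lambda$ is isolated in $\sigma(T)$, and $\infty$ otherwise.

\begin{theorem}\label{thm:main}
Let $X$ be a complex Banach lattice and let $k\in\Z$.
\begin{enumerate}
\item If $T$ is a positive operator on $X$ with spectral radius $1$, then
\[
\nu(\lambda,T)\leq\nu(\lambda^{k},T)\qquad(\lambda\in\T).
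\]
\item If $-A$ generates a positive $C_{0}$-semigroup on $X$ and $\sigma(A)\subseteq\{\Real\lambda\geq0\}$, then
\[
\nu(i\xi,A)\leq\nu(ik\xi,A)\qquad(\xi\in\R).
\]
\end{enumerate}
In particular, $\sigma(T)\cap\T$ is a union of subgroups of $\T$, and $\sigma(A)\cap i\R$ is a union of subgroups of $i\R$. The same holds with the spectrum replaced by the Fredholm essential spectrum.
\end{theorem}

The normalizations can be removed by rescaling. In the main text we prove (2) for all resolvent positive operators, and we deduce both parts from a single statement about positive kernels, Theorem \ref{thm:abstract}.

For $k=0$, part (1) contains the theorem of Niiro--Sawashima \cite{NS} and Lotz--Schaefer \cite{LS}: if $1$ is a pole of finite algebraic multiplicity, then so is every peripheral spectral value. Under growth assumptions, inequalities between the dimensions of peripheral eigenspaces were obtained in \cite{Gluck16}. Example \ref{ex:geometric} shows that in general one has to use algebraic multiplicities.

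The proof uses an estimate that resembles one of Rozendaal and Veraar \cite[Proposition 3.7 and Theorem 3.8]{RV}, who build on work of Weis. They view the resolvent on a vertical line as the Fourier transform $m$ of a positive kernel, and they bound the action of this kernel on bounded functions by the single operator $m(0)$. This requires no condition like \eqref{eq:Abel}. We apply our estimate to a kernel on the circle that records the phases of an eigenvector. If $Tx=\lambda x$ and $U$ is multiplication by the sign of $x$, then the operators $\lambda^{-j}U^{-j}TU^{j}$ are the Fourier coefficients of a positive kernel with total mass $T$. Integrating functions bounded by $1$ against this kernel gives a large family of operators with spectral radius at most $1$.

The operator $U$ and the use of ultrapowers come from the classical proofs, where a growth assumption then serves to arrange that $T|x|=|x|$. We do not need this equality. Instead we move along analytic discs inside the family above, and the maximum principle for the spectral radius, due to Vesentini \cite{Vesentini}, keeps the point $1$ in the spectrum.

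Section \ref{sec:application} concerns operators and semigroups of polynomial growth. There we bound $\|R(\lambda,T)\|$ by a power of $\|R(\lambda^{k},T)\|$, and we combine Theorem \ref{thm:main} with the growth bounds of \cite{RV}.

\section{Notation and preliminaries}

The open unit disc is $\D$, its boundary is $\T$, and $\C_{-}$ is the open left half-plane. The bounded operators on a complex Banach space $X$ are denoted by $\La(X)$. We write $R(\lambda,S)=(\lambda-S)^{-1}$, and $r(S)$ and $S'$ are the spectral radius and the adjoint of $S\in\La(X)$.

For Banach lattices we refer to \cite{Schaefer}. The notation $x>0$ means that $x\geq0$ and $x\neq0$. A positive operator $T$ satisfies $|Tx|\leq T|x|$, $r(T)\in\sigma(T)$, and $R(\mu,T)\geq0$ for $\mu>r(T)$. It is \emph{irreducible} if $\{0\}$ and $X$ are its only invariant closed ideals. If $|Sx|\leq T|x|$ for all $x\in X$, then $\|S^{n}\|\leq\|T^{n}\|$ for all $n$, and every $T$-invariant ideal is $S$-invariant. Closed ideals, quotients by closed ideals, duals and ultrapowers of Banach lattices are Banach lattices, and duals are Dedekind complete.

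We abbreviate $\nu(S):=\nu(1,S)$ for $S\in\La(X)$. The following properties will be used; see \cite[Chapters III and IV]{Kato} for the first three.
\begin{enumerate}
\item[(N1)] Similarity, taking adjoints and passing to an ultrapower preserve the spectrum and the rank of spectral projections. Hence they preserve $\nu$.
\item[(N2)] If $r(S)\leq1$, then $\nu(S)<\infty$ if and only if $I-S$ is a Fredholm operator.
\item[(N3)] Let $\nu(S)<\infty$ and let $\Gamma$ be a small circle around $1$. For $\tilde S$ close to $S$ in norm, the spectral projection of $\tilde S$ for the interior of $\Gamma$ has rank $\nu(S)$. In particular, $\nu(\tilde S)\leq\nu(S)$.
\item[(N4)] Let $r(S)\leq1$, let $J$ be a closed $S$-invariant subspace, and let $S_{J}$ and $S_{X/J}$ be the induced operators. Then $\nu(S)=\nu(S_{J})+\nu(S_{X/J})$. If $\nu(S)<\infty$ and $P$ is the spectral projection of $S$ at $1$, then $PJ\subseteq J$ and $\nu(S_{J})=\dim PJ$.
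\end{enumerate}
To see (N4), first suppose that $1$ is not an accumulation point of $\sigma(S)$. Then a punctured disc around $1$ lies in the unbounded component of $\rho(S)$, on which the resolvent leaves $J$ invariant. So $P$ induces the spectral projections of $S_{J}$ and $S_{X/J}$ at $1$, and the ranks add up. If $1$ is an accumulation point of $\sigma(S)\subseteq\sigma(S_{J})\cup\sigma(S_{X/J})$, then both sides are infinite.

Finally, we need Vesentini's theorem (see \cite{Vesentini} or \cite[Section 3.4]{Aupetit}): if $F$ is a holomorphic function on a domain in $\C$ with values in a Banach algebra, then $w\mapsto r(F(w))$ is subharmonic.

\section{Cyclicity results}

\subsection{Analytic families}

It is known that the peripheral spectrum is constant in an analytic family whose spectral radius attains its maximum \cite[Section 3.4]{Aupetit}. We need the following version with multiplicities.

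\begin{lemma}\label{lem:disc}
Let $X$ be a Banach space and let $F:\D\to\La(X)$ be holomorphic, with $r(F(w))\leq1$ for all $w\in\D$. Then $\nu(F(w))$ does not depend on $w$.
\end{lemma}

\begin{proof}
If $\dim X=\infty$, then the spectral radius of $I+F(w)$ in the Calkin algebra is a subharmonic function of $w$. It is at most $2$, with equality exactly when $I-F(w)$ is not Fredholm. By the maximum principle and (N2), $\nu(F(w))$ is either infinite for all $w$ or finite for all $w$. So, whatever the dimension of $X$, we may assume that it is finite for all $w$.

Fix $w_{0}\in\D$ and set $n:=\nu(F(w_{0}))$. For $w$ near $w_{0}$ let $P(w)$ be the rank $n$ spectral projection of $F(w)$ given by (N3). The function $\tau(w):=\tr(F(w)P(w))$ is holomorphic, and it is the sum of the $n$ eigenvalues of $F(w)$ inside $\Gamma$. These lie in $\overline{\D}$, so $|\tau(w)|\leq n=\tau(w_{0})$. Hence $\tau\equiv n$ near $w_{0}$, which forces all $n$ eigenvalues to equal $1$. Thus $\nu(F(\cdot))$ is locally constant, and therefore constant.
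\end{proof}

The next lemma is only needed for the statement about multiplicities. Comparison results of this kind are well known; see e.g.\ \cite{Gao}.

\begin{lemma}\label{lem:strict}
Let $0\leq S\leq T$ be operators on a Banach lattice $X$. Suppose that $T$ is irreducible, $r(T)\leq1$ and $1\leq\nu(S)<\infty$. Then $S=T$.
\end{lemma}

\begin{proof}
Set $S_{w}:=S+w(T-S)$. Then $|S_{w}x|\leq T|x|$ for $w\in\D$ and $x\in X$, so $\nu(S_{w})=\nu(S)$ by Lemma \ref{lem:disc}. Let $t\in(0,1)$. Then $r(S_{t})=1$ is a pole of the resolvent of $S_{t}$, of order $p$ say. The operator
\[
L:=\lim_{\mu\downarrow1}(\mu-1)^{p}R(\mu,S_{t})
\]
is positive and nonzero, and $S_{t}L=LS_{t}=L$. Hence there are $y_{t}>0$ in $X$ and $y_{t}'>0$ in $X'$ with $S_{t}y_{t}=y_{t}$ and $S_{t}'y_{t}'=y_{t}'$. Since $tT\leq S_{t}$, both the closed ideal generated by $y_{t}$ and the closed ideal $\{x\mid\langle|x|,y_{t}'\rangle=0\}$ are $T$-invariant. So the former is $X$ and the latter is $\{0\}$.

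For $0<s<t<1$ one now has
\[
\langle y_{t},y_{s}'\rangle=\langle S_{t}y_{t},y_{s}'\rangle=\langle y_{t},y_{s}'\rangle+(t-s)\langle(T-S)y_{t},y_{s}'\rangle .
\]
Therefore $(T-S)y_{t}=0$. As $T-S$ is positive, it vanishes on the dense ideal generated by $y_{t}$.
\end{proof}

\subsection{Positive kernels}

Let $X$ be a Banach lattice and let $m:\Z\to\La(X)$. For a trigonometric polynomial $p(z)=\sum_{j}c_{j}z^{j}$ set $m[p]:=\sum_{j}c_{j}m(j)$. We say that $m$ is of \emph{positive type} if $m[p]\geq0$ whenever $p\geq0$ on $\T$. One should think of $m$ as the Fourier transform of a positive kernel on $\T$. The following estimate is the analogue for such kernels of the case $p=\infty$ of \cite[Proposition 3.7]{RV}.

\begin{proposition}\label{prop:kernel}
Let $m$ be of positive type. Then $p\mapsto m[p]$ extends to a bounded linear map from $C(\T)$ to $\La(X)$ such that $m[f]\geq0$ for $f\geq0$, and
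\begin{equation}\label{eq:domination}
|m[f]x|\leq\|f\|_{\infty}\,m(0)|x|\qquad(f\in C(\T),\ x\in X).
\end{equation}
In particular, $\|m[f]^{n}\|\leq\|m(0)^{n}\|$ for all $n$ and $r(m[f])\leq r(m(0))$ if $\|f\|_{\infty}\leq1$.
\end{proposition}

\begin{proof}
For a real-valued trigonometric polynomial $p$, the operators $m[\|p\|_{\infty}\pm p]$ are positive, with sum $2\|p\|_{\infty}m(0)$ and difference $2m[p]$. This gives \eqref{eq:domination} for such $p$, and hence the bounded extension. The extension is positive because a nonnegative $f$ is the uniform limit of its nonnegative Fej\'er means.

Every $f\in C(\T)$ is a uniform limit of functions $g=\sum_{l}f(z_{l})\phi_{l}$, where $(\phi_{l})_{l}$ is a finite continuous partition of unity and $z_{l}\in\T$. For these,
\[
|m[g]x|\leq\|f\|_{\infty}\sum_{l}m[\phi_{l}]|x|=\|f\|_{\infty}m(0)|x| ,
\]
and \eqref{eq:domination} follows in the limit.
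\end{proof}

The lattice structure allows us to absorb the phase of an approximate eigenvector into the kernel.

\begin{lemma}\label{lem:twist}
Let $m$ be of positive type on $X$, and set
\[
\eta:=\inf\{\|x-m(1)'x\|\mid x\in X',\ \|x\|=1\}.
\]
Then there exist a Banach lattice $\tilde X$, a sequence $\tilde m:\Z\to\La(\tilde X)$ of positive type, and a unit vector $y\geq0$ in $\tilde X$ such that $\|y-\tilde m(1)y\|=\eta$ and each $\tilde m(j)$ is isometrically similar to an ultrapower of $m(j)'$.
\end{lemma}

\begin{proof}
Choose unit vectors $x_{l}\in X'$, $l\in\N$, with $\|x_{l}-m(1)'x_{l}\|\to\eta$, and fix $l$ for the moment. Since $X'$ is Dedekind complete, the principal ideal generated by $|x_{l}|$ is isomorphic to $C(\Omega)$ for a Stonean space $\Omega$. Here $|x_{l}|$ corresponds to $1$ and $x_{l}$ to a unimodular function. Partition $\Omega$ into finitely many clopen sets on which this function oscillates by at most $1/l$. Take the projections onto the bands in $X'$ generated by the indicators of these sets, together with the complementary band projection. This gives mutually disjoint band projections $Q_{1},\ldots,Q_{N}$ with sum $I$, and numbers $u_{1},\ldots,u_{N}\in\T$, such that $U_{l}:=\sum_{a}u_{a}Q_{a}$ satisfies
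\[
\big\|U_{l}|x_{l}|-x_{l}\big\|\leq1/l .
\]
The operator $U_{l}$ is an invertible isometry, because $|U_{l}x|=|x|$ for all $x\in X'$. If $p(z)=\sum_{j}c_{j}z^{j}\geq0$ on $\T$, then
\[
\sum_{j}c_{j}U_{l}^{-j}m(j)'U_{l}^{j}=\sum_{a,b}Q_{a}\,m[p(\overline{u_{a}}u_{b}\,\cdot\,)]'\,Q_{b}\geq0 .
\]
Now let $\tilde X$ be the ultrapower of $X'$ along a free ultrafilter on $\N$. Let $\tilde m(j)$ be the operator given by the sequence $(U_{l}^{-j}m(j)'U_{l}^{j})_{l}$, and let $y$ be the class of $(|x_{l}|)_{l}$. Then $\tilde m$ is of positive type, the isometry $(U_{l}^{j})_{l}$ provides the required similarity, and
\[
\|y-\tilde m(1)y\|=\lim_{l}\big\|(I-m(1)')U_{l}|x_{l}|\big\|=\eta .\qedhere
\]
\end{proof}

Next we localize the kernel near the point $1\in\T$. For each $\delta\in(0,1)$ fix a continuous $\chi_{\delta}:\T\to[0,1]$ with $\chi_{\delta}(z)=1$ for $|z-1|\leq\delta/2$ and $\chi_{\delta}(z)=0$ for $|z-1|\geq\delta$. Then
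\begin{equation}\label{eq:cutoff}
\|\chi_{\delta}\cdot(1-z^{k})\|_{\infty}\leq|k|\delta\qquad(k\in\Z).
\end{equation}
Set $t_{\delta}:=1-\delta^{2}/16$.

\begin{lemma}\label{lem:super}
Let $m$ be of positive type on $X$, and let $y\geq0$ and $\delta\in(0,1)$. Then
\[
y\leq m[\chi_{\delta}+t_{\delta}(1-\chi_{\delta})]\,y+|y-m(1)y| .
\]
\end{lemma}

\begin{proof}
Set $e:=|y-m(1)y|$. By \eqref{eq:domination},
\[
y\leq|m(1)y|+e\leq m(0)y+e .
\]
The operators $m[\Real z]$ and $m[\Imag z]$ are real, so also
\[
y\leq\Real(m(1)y)+e=m[\Real z]\,y+e .
\]
Averaging these inequalities gives $y\leq m[h]y+e$ for
\[
h(z):=\tfrac12(1+\Real z)=1-\tfrac14|z-1|^{2}.
\]
Since $h\leq1$ everywhere and $h(z)\leq t_{\delta}$ for $|z-1|\geq\delta/2$, one has $h\leq\chi_{\delta}+t_{\delta}(1-\chi_{\delta})$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $m$ be of positive type with $r(m(0))\leq1$.
\begin{enumerate}
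\item For each $k\in\Z$ one has $\nu(m[\chi_{\delta}])\leq\nu(m(k))$ for all sufficiently small $\delta$.
\item If $m(1)y=y$ for some $y>0$, then $\nu(m[\chi_{\delta}])\geq1$ for all $\delta\in(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\in\Z$ and $w\in\D$ set
\[
F_{k}(w):=m[\chi_{\delta}+w(1-\chi_{\delta})z^{k}].
\]
The function in brackets is bounded by $1$, so $r(F_{k}(w))\leq1$ by Proposition \ref{prop:kernel}. Lemma \ref{lem:disc} now yields
\begin{equation}\label{eq:constant}
\nu(F_{k}(w))=\nu(F_{k}(0))=\nu(m[\chi_{\delta}])\qquad(w\in\D).
\end{equation}

For (1) we may assume that $\nu(m(k))<\infty$. By \eqref{eq:domination} and \eqref{eq:cutoff},
\[
\|F_{k}(1-\delta)-m(k)\|\leq(|k|+1)\delta\|m(0)\| .
\]
So the claim follows from (N3) and \eqref{eq:constant}.

For (2), note that $F_{0}(t_{\delta})$ is positive and that $F_{0}(t_{\delta})y\geq y$ by Lemma \ref{lem:super}. Hence $r(F_{0}(t_{\delta}))=1$, and this number belongs to the spectrum of $F_{0}(t_{\delta})$. Now use \eqref{eq:constant} with $k=0$.
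\end{proof}

\subsection{The abstract theorem}

We can now prove the result from which Theorem \ref{thm:main} will be derived. Cyclicity itself is obtained in the first step of the proof.

\begin{theorem}\label{thm:abstract}
Let $X$ be a Banach lattice and let $m:\Z\to\La(X)$ be of positive type, with $r(m(0))\leq1$. Then $\nu(m(1))\leq\nu(m(k))$ for all $k\in\Z$.
\end{theorem}

\begin{proof}
Fix $k$. We may assume that $n:=\nu(m(k))$ is finite, and we use induction on $n$, for all $X$ and $m$ simultaneously.

\emph{Step 1: the case $n=0$.} Let $n$ be arbitrary for now. There is nothing to prove if $\nu(m(1))=0$. Otherwise $1$ is a boundary point of $\sigma(m(1)')$, because $r(m(1))\leq1$, and so $\eta=0$ in Lemma \ref{lem:twist}. By that lemma and (N1) we may assume that $m(1)y=y$ for some $y>0$. Lemma \ref{lem:local} then gives
\begin{equation}\label{eq:squeeze}
1\leq\nu(m[\chi_{\delta}])\leq n
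\end{equation}
for all small $\delta$. In particular $n\geq1$, which proves the theorem for $n=0$.

\emph{Step 2: reduction to an irreducible kernel.} Now let $n\geq1$, and keep the assumptions of Step 1. Let $\mathcal{J}$ be the set of closed $m(0)$-invariant ideals. By \eqref{eq:domination}, each $J\in\mathcal{J}$ is invariant under every $m[f]$. So $m$ induces sequences $m_{J}$ and $m_{X/J}$, and these satisfy the hypotheses of the theorem. If $0<\nu(m_{J}(k))<n$ for some $J\in\mathcal{J}$, then the induction hypothesis applies to both, and (N4) completes the proof.

Hence we may assume that $PJ=\{0\}$ or $PJ=PX$ for each $J\in\mathcal{J}$, where $P$ is the spectral projection of $m(k)$ at $1$. Let $J_{1}$ be the intersection of all $J\in\mathcal{J}$ that contain $PX$. Let $J_{0}$ be the closure of the sum of all $J\in\mathcal{J}$ that are contained in $J_{1}\cap\ker P$. Then $J_{0},J_{1}\in\mathcal{J}$, and (N4) gives
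\begin{equation}\label{eq:pieces}
\nu(m_{J_{0}}(k))=\nu(m_{X/J_{1}}(k))=0,\qquad\nu(m_{Y}(k))=n,
\end{equation}
where $Y:=J_{1}/J_{0}$. Let $J\in\mathcal{J}$ satisfy $J_{0}\subseteq J\subseteq J_{1}$. If $PJ=\{0\}$, then $J=J_{0}$. Otherwise $PX=PJ\subseteq J$, and then $J=J_{1}$. Thus $m_{Y}(0)$ is irreducible.

\emph{Step 3: the kernel on $Y$ is a point mass.} By \eqref{eq:pieces} and the case $n=0$, the operators induced by $m(1)$ on $J_{0}$ and $X/J_{1}$ have $\nu=0$. By Lemma \ref{lem:local}(1), the same is true for those induced by $m[\chi_{\delta}]$ if $\delta$ is small. It follows from (N4) and \eqref{eq:squeeze} that
\[
\nu(m(1))=\nu(m_{Y}(1))\qquad\text{and}\qquad1\leq\nu(m_{Y}[\chi_{\delta}])\leq n
\]
for all small $\delta$. Lemma \ref{lem:strict}, applied to $m_{Y}[\chi_{\delta}]\leq m_{Y}(0)$, shows that $m_{Y}[1-\chi_{\delta}]=0$.

For real-valued $f\in C(\T)$ one has $\pm(1-\chi_{\delta})f\leq\|f\|_{\infty}(1-\chi_{\delta})$. So $m_{Y}[(1-\chi_{\delta})f]=0$ for such $f$, and by linearity for all $f\in C(\T)$. Consequently, for $j\in\Z$,
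\[
\|m_{Y}(0)-m_{Y}(j)\|=\|m_{Y}[\chi_{\delta}\cdot(1-z^{j})]\|\leq|j|\delta\|m_{Y}(0)\| .
\]
Letting $\delta\downarrow0$ gives $m_{Y}(j)=m_{Y}(0)$ for all $j$. Hence $\nu(m(1))=\nu(m_{Y}(1))=\nu(m_{Y}(k))=n$.
\end{proof}

\subsection{Operators and semigroups}

For generators, the relevant sequence of positive type is obtained by sampling the resolvent on a vertical line.

\begin{lemma}\label{lem:resolvent}
Let $A$ be a closed operator on a Banach lattice such that $\C_{-}\subseteq\rho(A)$ and $(b+A)^{-1}\geq0$ for all large $b>0$. Let $\xi\in\R$. Then
\[
m(j):=(1-ij\xi+A)^{-1}\qquad(j\in\Z)
\]
is of positive type, $r(m(0))\leq1$, and $\nu(m(j))=\nu(ij\xi,A)$ for all $j\in\Z$.
\end{lemma}

\begin{proof}
The spectral mapping theorem for resolvents also identifies the spectral projections at isolated points \cite[Section IV.1]{EN}. It gives the last claim, as well as $r(b(b+A)^{-1})\leq1$ for all $b>0$. For large $b$ set
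\[
m_{b}(j):=\big(b(1-e^{-(1-ij\xi)/b})+A\big)^{-1}=\sum_{n=0}^{\infty}e^{ijn\xi/b}e^{-n/b}b^{n}(b+A)^{-n-1}.
\]
For a trigonometric polynomial $p\geq0$ one has
\[
m_{b}[p]=\sum_{n=0}^{\infty}p(e^{in\xi/b})e^{-n/b}b^{n}(b+A)^{-n-1}\geq0 .
\]
Since $m_{b}(j)\to m(j)$ in norm as $b\to\infty$, it follows that $m[p]\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), set $m(j):=\lambda^{-j}T$. Then $m[p]=p(\overline{\lambda})T$, so $m$ is of positive type, and $\nu(m(j))=\nu(\lambda^{j},T)$. Now apply Theorem \ref{thm:abstract}. For (2), and more generally for any $A$ as in Lemma \ref{lem:resolvent}, apply Theorem \ref{thm:abstract} to the sequence from that lemma.

The spectrum consists of the points where $\nu\geq1$. On $\T$ and on $i\R$, respectively, the essential spectrum consists of the points where $\nu=\infty$. This follows from (N2) and, in case (2), from the identity $A-i\xi=(I-m(1))(1-i\xi+A)$. The final statements follow.
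\end{proof}

\subsection{Auxiliary results}

We first record what cyclicity says about the shape of the peripheral spectrum.

\begin{corollary}\label{cor:shape}
Let $T$ be a positive operator on a Banach lattice with $r(T)\leq1$. Then either $\T\subseteq\sigma(T)$, or there is a $d\in\N$ such that $\lambda^{d}=1$ for all $\lambda\in\sigma(T)\cap\T$.
\end{corollary}

\begin{proof}
The set $\sigma(T)\cap\T$ is closed and is a union of subgroups. If it contains an element of infinite order, or elements of arbitrarily large finite order, then it is dense in $\T$.
\end{proof}

The next statement is a spectral counterpart of \cite[Proposition 3.7]{RV}. For $n=1$ and $\lambda=1$ it concerns the imaginary characteristic roots of the renewal equation $u=K*u+f$.

\begin{corollary}
Let $X$ be a Banach lattice and let $K:\R^{n}\to\La(X)$ be such that $K(t)\geq0$ for all $t$ and $K(\cdot)x\in L^{1}(\R^{n};X)$ for all $x\in X$. Set $\widehat K(\xi)x:=\int_{\R^{n}}e^{-i\xi\cdot t}K(t)x\,\mathrm{d}t$, and suppose that $r(\widehat K(0))\leq1$. Then
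\[
\nu(\lambda,\widehat K(\xi))\leq\nu(\lambda^{k},\widehat K(k\xi))\qquad(\lambda\in\T,\ \xi\in\R^{n},\ k\in\Z).
\]
\end{corollary}

\begin{proof}
For $m(j):=\lambda^{-j}\widehat K(j\xi)$ one has $m[p]x=\int p(\overline{\lambda}e^{-i\xi\cdot t})K(t)x\,\mathrm{d}t$. So $m$ is of positive type, and Theorem \ref{thm:abstract} applies.
\end{proof}

R\"abiger and Wolff \cite{RW} showed that, under a growth assumption, the peripheral spectrum increases under domination. No such assumption is needed here either.

\begin{corollary}
Let $0\leq S\leq T$ be operators on a Banach lattice with $r(T)=1$. Then $\nu(\lambda,S)\leq\nu(\lambda,T)$ for all $\lambda\in\T$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:disc} to $F(w):=\overline{\lambda}(S+w(T-S))$, let $w\uparrow1$, and use (N3).
\end{proof}

\begin{example}\label{ex:geometric}
Theorem \ref{thm:main} is false for geometric multiplicities. On $\C^{4}$ let
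\[
T:=\begin{pmatrix}V&W\\0&V\end{pmatrix},\qquad V:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad W:=\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
Then $\nu(-1,T)=\nu(1,T)=2$, whereas $\dim\ker(I+T)=2$ and $\dim\ker(I-T)=1$.
\end{example}

\section{Application to operators and semigroups of polynomial growth}\label{sec:application}

If the growth is polynomial, then the proof of cyclicity can be made effective. The resolvent condition in part (2) below is the one studied in \cite{RV}. We do not expect the exponent $6(\alpha+1)$ to be optimal.

\begin{theorem}\label{thm:quantitative}
For all $\alpha\geq0$, $K\geq1$ and $k\in\Z$ there exists a $C\geq0$ such that the following holds on every Banach lattice.
\begin{enumerate}
\item Let $T$ be a positive operator with $\|T^{n}\|\leq K(n+1)^{\alpha}$ for all $n\geq0$. If $\lambda\in\T$ and $\lambda^{k}\in\rho(T)$, then $\lambda\in\rho(T)$ and
\[
\|R(\lambda,T)\|\leq C\big(1+\|R(\lambda^{k},T)\|\big)^{6(\alpha+1)}.
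\]
\item Let $-A$ generate a positive $C_{0}$-semigroup, with $\C_{-}\subseteq\rho(A)$ and
\begin{equation}\label{eq:RV}
\|(a+A)^{-1}\|\leq K(a^{-\alpha}+1)\qquad(a>0).
\end{equation}
If $\xi\in\R$ and $ik\xi\in\rho(A)$, then $i\xi\in\rho(A)$ and
\[
\|R(i\xi,A)\|\leq C\big(1+\|R(ik\xi,A)\|\big)^{6(\alpha+1)}.
\]
\end{enumerate}
\end{theorem}

Both parts follow from the next lemma.

\begin{lemma}\label{lem:quantitative}
Let $m$ be of positive type with $\|m(0)^{n}\|\leq K(n+1)^{\alpha}$ for all $n\geq0$. Let $k\in\Z$ and $M\geq1$ be such that $I-m(k)$ is invertible with $\|(I-m(k))^{-1}\|\leq M$. Then $I-m(1)$ is invertible and
\[
\|(I-m(1))^{-1}\|\leq CM^{6(\alpha+1)},
\]
where $C$ depends only on $K$, $\alpha$ and $k$.
\end{lemma}

\begin{proof}
All constants below depend only on $K$, $\alpha$ and $k$. By Theorem \ref{thm:abstract}, $I-m(1)$ is invertible. By Lemma \ref{lem:twist} we may assume that there is a unit vector $y\geq0$ such that
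\[
\|y-m(1)y\|=\eta:=\|(I-m(1))^{-1}\|^{-1}.
\]
Note that $\|m(0)\|\leq2^{\alpha}K$. Set
\[
\varrho:=\frac{1}{4M},\qquad\delta:=\frac{\varrho}{2^{\alpha}K(|k|+1)},\qquad t:=t_{\delta},\qquad\psi(z):=\frac{z^{k}-t}{1-tz^{k}},
\]
and for $|w|\leq1$ define
\[
f_{w}:=\chi_{\delta}+(1-\chi_{\delta})\frac{t+w\psi}{1+tw\psi},\qquad B_{w}:=\tfrac12(I+m[f_{w}]).
\]
As $|\psi|=1$ on $\T$, one has $\|f_{w}\|_{\infty}\leq1$, and $B_{w}$ is holomorphic in $w$ on a neighborhood of $\overline{\D}$. By Proposition \ref{prop:kernel} and the binomial theorem,
\begin{equation}\label{eq:everywhere}
\|B_{w}^{n}\|\leq K(n+1)^{\alpha}\qquad(|w|\leq1,\ n\geq0).
\end{equation}

We first improve \eqref{eq:everywhere} near $w=1$. One has $f_{1}=\chi_{\delta}+(1-\chi_{\delta})z^{k}$ and $|\partial_{w}f_{w}|\leq2/(1-t)=32/\delta^{2}$. Let $|w|\leq1$ and $|w-1|\leq\delta^{3}/32$. Then $\|f_{w}-z^{k}\|_{\infty}\leq(|k|+1)\delta$ by \eqref{eq:cutoff}, so that $\|m[f_{w}]-m(k)\|\leq\varrho$. A Neumann series now gives
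\[
\|R(\mu,m[f_{w}])\|\leq2M\qquad(|\mu-1|\leq\varrho).
\]
Set $a:=\varrho^{2}/8$. Then $\sigma(m[f_{w}])$ lies in
\[
G:=\{\mu\in\C\mid|\mu|<1+a,\ |\mu-1|>\varrho\}.
\]
For $|\mu|=1+a$ the norm of the resolvent is at most $K\sum_{n\geq0}(n+1)^{\alpha}(1+a)^{-n-1}$. So it is at most $C_{1}M^{2\alpha+2}$ on all of $\partial G$. Moreover, on $\partial G$,
\[
|1+\mu|^{2}=2+2|\mu|^{2}-|1-\mu|^{2}\leq4-\varrho^{2}/4 .
\]
Integrating $((1+\mu)/2)^{n}R(\mu,m[f_{w}])$ over $\partial G$ yields a $C_{2}\geq1$ such that
\begin{equation}\label{eq:arc}
\|B_{w}^{n}\|\leq C_{2}M^{2\alpha+2}e^{-n/(512M^{2})}\qquad(n\geq0).
\end{equation}

The function $w\mapsto\log\|B_{w}^{n}\|$ is subharmonic, and \eqref{eq:arc} holds on an arc of $\T$ with normalized length $\delta^{3}/(32\pi)$, which is a constant multiple of $M^{-3}$. The mean value inequality, \eqref{eq:everywhere} and \eqref{eq:arc} therefore give a $c>0$ such that
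\[
\log\|B_{0}^{n}\|\leq\log\big(K(n+1)^{\alpha}\big)+\log\big(C_{2}M^{2\alpha+2}\big)-cnM^{-5}.
\]
Let $n:=\lceil NM^{6}\rceil$ for $N\geq1$. The right-hand side is then at most $(C_{3}(1+\log N)-cN)M$. So we can fix $N$, independently of $M$, such that $\|B_{0}^{n}\|\leq\frac12$.

Finally, $f_{0}=\chi_{\delta}+t_{\delta}(1-\chi_{\delta})$. Hence $B_{0}\geq0$, and Lemma \ref{lem:super} gives $y\leq B_{0}y+\frac12e$ with $e:=|y-m(1)y|$. By iteration,
\[
y\leq B_{0}^{n}y+\frac12\sum_{j=0}^{n-1}B_{0}^{j}e .
\]
Taking norms yields $1\leq\frac12+\frac12Kn^{\alpha+1}\eta$. Thus $\eta^{-1}\leq Kn^{\alpha+1}\leq CM^{6(\alpha+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quantitative}]
For (1), apply Lemma \ref{lem:quantitative} to $m(j)=\lambda^{-j}T$. For (2), let $m$ be as in Lemma \ref{lem:resolvent}. Then $(I-m(j))^{-1}=I-R(ij\xi,A)$ whenever $ij\xi\in\rho(A)$. For $n\geq1$ and $s:=1-1/n$ one has
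\[
0\leq s^{n-1}m(0)^{n}\leq\sum_{j=0}^{\infty}s^{j}m(0)^{j+1}=(1/n+A)^{-1}.
\]
So \eqref{eq:RV} implies that $\|m(0)^{n}\|\leq6K(n+1)^{\alpha}$ for all $n\geq0$, and Lemma \ref{lem:quantitative} applies with $6K$ in place of $K$.
\end{proof}

We end with a consequence for asymptotic behavior. It uses a theorem of Allan and Ransford \cite{AR}: if $\|S^{n}\|\leq\mu_{n}$, $\mu_{n+1}/\mu_{n}\to1$ and $\sigma(S)\cap\T\subseteq\{1\}$, then $\|S^{n+1}-S^{n}\|=o(\mu_{n})$.

\begin{corollary}
Let $\alpha\geq0$.
\begin{enumerate}
\item Let $T$ be a positive operator on a Banach lattice with $\|T^{n}\|=O(n^{\alpha})$ and $\T\not\subseteq\sigma(T)$. Then there is a $d\in\N$ such that $\|T^{n+d}-T^{n}\|=o(n^{\alpha})$.
\item Let $-A$ generate a positive, eventually norm continuous $C_{0}$-semigroup $(T(t))_{t\geq0}$ on an $L^{p}$-space, $1\leq p<\infty$. Suppose that $\C_{-}\subseteq\rho(A)$ and that \eqref{eq:RV} holds. Then $\sigma(A)\cap i\R\subseteq\{0\}$, and $\|T(t+s)-T(t)\|=o(t^{\alpha})$ as $t\to\infty$ for each $s>0$.
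\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $d$ be as in Corollary \ref{cor:shape} and apply the Allan--Ransford theorem to $T^{d}$.

In (2), eventual norm continuity implies that $\sigma(A)\cap i\R$ is bounded and that $\sigma(T(s))\setminus\{0\}=e^{-s\sigma(A)}$ (see \cite[Theorems II.4.18 and IV.3.10]{EN}). By Theorem \ref{thm:main}, $\sigma(A)\cap i\R\subseteq\{0\}$, and so $\sigma(T(s))\cap\T\subseteq\{1\}$. For positive semigroups on $L^{p}$, \eqref{eq:RV} implies that $\|T(t)\|\leq C(t^{\alpha}+1)$ for all $t\geq0$, by \cite[Theorem 3.8]{RV}. Now apply the Allan--Ransford theorem to $T(s)$, and write $t=ns+u$ with $0\leq u<s$.
\end{proof}

\end{document}
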